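\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\h}{\mathcal H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Eq}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sX}{\mathsf X}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Equilibrium without a heat bath:\\ one weak interaction thermalizes every finite-range spin system}
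\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a single translation invariant interaction $\Psi$ on $\Z^d$, decaying faster than any prescribed power, such that the following holds for {\it every} finite-range interaction $\Phi$ and {\it every} coupling constant $\lambda\neq0$. In a large periodic box, all eigenstates of $\Phi+\lambda\Psi$ are thermal (strong eigenstate thermalization). Every initial state with a sharp energy density reaches equilibrium in a time polynomial in the volume. If $\Phi$ is varied on such a time scale, the system follows the curve of constant thermodynamic entropy, even through phase transitions. In infinite volume, all translation invariant stationary states are mixtures of equilibrium states. There is no reservoir and no noise.

The proof has three ingredients: a bound on the number of random parameters on which a state can depend, a lower bound on golden rule rates that needs no information about the spectrum, and a choice of supports that prevents the terms of $\Psi$ from undoing each other.
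\end{abstract}

\section{Introduction}

A small quantum system weakly coupled to an ideal heat bath returns to equilibrium. This was proved in [JP, BFS, DJ] and, uniformly at low temperature for a class of physical couplings, by Fr\"ohlich and Merkli [FM]. In these works the bath is a free field, and it is put in a thermal state by hand. Thermodynamics makes two stronger claims about an {\it isolated} body. However it is prepared, it settles into an equilibrium state determined by its energy (the {\it zeroth law}). And if its parameters are changed slowly, it passes through equilibrium states of constant entropy ({\it reversibility} of quasi-static processes).

These claims are not true for all Hamiltonians. They fail for the Ising model, and even non-integrable Hamiltonians can have non-thermal eigenstates [SM]. The traditional reply, which goes back to Planck's speck of carbon in a cavity, is that a very weak additional interaction removes such exceptions. We prove a version of this reply for quantum spin systems. The additional interaction $\Psi$ is time independent and translation invariant, and it acts on the original spins only. It is chosen once, and it then works for all finite-range Hamiltonians at all non-zero couplings. Theorem \ref{zeroth} is the zeroth law, including the statement that {\it all} eigenstates are thermal. Theorem \ref{adiab} is reversibility. Theorem \ref{infinite} concerns the infinite system.

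Let us describe earlier work. The hypothesis that eigenstates are thermal is due to Deutsch [De] and Srednicki [Sr]. Deutsch also proposed to derive it from a small random perturbation, and we follow that idea. The hypothesis is a theorem for Wigner matrices [CES]. For translation invariant lattice systems one knows that {\it most} eigenstates are thermal [BKL, Mo], but this does not imply thermalization of a given initial state. In [BWGE], thermalization of weakly entangled initial states is proved after a randomization of the whole Hamiltonian, which is adapted to that Hamiltonian. Approach to equilibrium in infinite spin systems is formulated as a problem in [JPT1], and structural results are obtained there and in [JPS]. The classification of stationary states is the ``Boltzmann hypothesis'', which is assumed in the derivation of hydrodynamics in [NY]. Adiabatic theorems are known for gapped ground states [BDF] and for small systems in contact with a bath [AF]. The problem for closed systems at positive temperature is discussed in [JPT2].

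The results have the following limitations. The interaction $\Psi$ contains many-body terms of all sizes, so nothing is claimed for a Hamiltonian of strictly finite range. The equalization of temperature across a box of side $N$ uses a term of $\Psi$ of diameter close to $N$, whose norm is a large negative power of $N$. In infinite volume we obtain a mixture of equilibrium states, and we do not prove that only one temperature occurs in it.

\subsection{The model}

Each site of $\Z^d$, $d\geq1$, carries the space $\mathbb C^q$, $q\ge2$. We write $\h_X$ for the Hilbert space of a finite set $X$, and $\tau_x$ for translations. An {\it interaction} is a translation covariant family of selfadjoint operators $\Phi(X)$ on $\h_X$. With diameters taken in the maximum norm, we set
\[
\|\Phi\|_p=\sum_{X\ni0}(1+\diam X)^p\|\Phi(X)\|,\qquad H_X(\Phi)=\sum_{Y\subset X}\Phi(Y).
\]
Let $\T_N=(\Z/N\Z)^d$ and $n=N^d$. The periodic Hamiltonian $H_N(\Phi)$ is the sum of the $n$ translates of $\Phi(X)$, over one set $X$ from each translation class with $\diam X<N$. For an observable $A$ on $\T_N$ we put $\overline A=n^{-1}\sum_{x\in\T_N}\tau_x(A)$.

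Let $\mathcal S$ be the compact convex set of translation invariant states of the infinite system. The mean entropy $s(\omega)$ is affine and upper semicontinuous on $\mathcal S$. It equals the infimum of $S(\omega_b)/|b|$ over cubes $b$, where $S$ is the von Neumann entropy. The mean energy is $e_\Phi(\omega)=\sum_{X\ni0}\omega(\Phi(X))/|X|$. Its range is an interval $[e_-(\Phi),e_+(\Phi)]$, whose endpoints are the limits of the extreme eigenvalues of $H_b(\Phi)/|b|$. See [BR, Section 6.2] for these facts. The {\it thermodynamic entropy} is the continuous concave function
\[
s_\Phi(e)=\max\{s(\omega):\ \omega\in\mathcal S,\ e_\Phi(\omega)=e\}.
\]

{\it Definition.} For $e_-(\Phi)<e<e_+(\Phi)$, the set $\Eq(\Phi,e)$ of {\it equilibrium states} consists of the states attaining this maximum. For $e=e_\pm(\Phi)$ it consists of all $\omega\in\mathcal S$ with $e_\Phi(\omega)=e$. The {\it thermal values} of a selfadjoint local observable $A$ form the compact interval
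\[
[A]_{\Phi,e}=\{\omega(A):\omega\in\Eq(\Phi,e)\}.
\]

For interior $e$, the states in $\Eq(\Phi,e)$ maximize $s-\beta e_\Phi$, where $\beta$ is a slope of $s_\Phi$ at $e$. They are thus the usual equilibrium states at inverse temperature $\beta$. The interval $[A]_{\Phi,e}$ is a single point unless phases coexist.

We detect low entropy by means of the observables $A=-|b_0|^{-1}\log\varrho$, where $b_0$ is a cube and $\varrho$ runs over a countable dense set of invertible density matrices on $\h_{b_0}$. Call this countable family $\mathcal A$, and put $A_X=\sum_{x:\,b_0+x\subset X}\tau_x(A)$.

\begin{lemma}\label{thermo}
Consider interactions with $\|\Phi\|_0<\infty$.
\begin{itemize}
\item[(i)] $s_\Phi(e)$ is locally Lipschitz in $(\Phi,e)$ on the open set $e_-(\Phi)<e<e_+(\Phi)$.
\item[(ii)] For $\delta>0$, the spectral subspace of $H_b(\Phi)/|b|$ for $[e-\delta,e+\delta]$ has dimension at least $\exp(|b|(s_\Phi(e)-o(1)))$, as the cube $b$ grows.
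\item[(iii)] $s(\omega)=\inf_{A\in\mathcal A}\omega(A)$. Moreover $\log\tr \ee^{-A_X}\le o(|X|)$ if $X$ is a disjoint union of cubes whose sides tend to infinity.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Concave functions with values in $[0,\log q]$ are uniformly Lipschitz away from the endpoints. Also $s_{\Phi'}(e_{\Phi'}(\omega))\ge s(\omega)$ and $|e_{\Phi'}(\omega)-e_\Phi(\omega)|\le\|\Phi'-\Phi\|_0$. Apply this to a maximizer $\omega$.

(ii) Restrict a maximizer to a large fixed cube, take the product of copies of this restriction, and average over translations. This gives an ergodic state with entropy at least $s_\Phi(e)$ and energy within $\delta/2$ of $e$. In this state the spectral projection has probability $1-o(1)$. Hence $|b|s_\Phi(e)$ is at most the logarithm of its rank plus $o(|b|)$.

(iii) The first claim follows from $S(\omega_{b_0})=\inf_\varrho\omega(-\log\varrho)$. For the second, $A_X$ is the average, over the $|b_0|$ tilings of $\Z^d$ by translates of $b_0$, of the sum of $-\log\varrho$ over the tiles inside $X$. For each tiling, the trace of the exponential is $q$ to the number of uncovered sites. Now use the convexity of $\log\tr\exp$.
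\end{proof}

\subsection{The perturbation}\label{pert}

Fix an integer $p\ge2d+2$. It may be as large as we please.

{\it Designs.} A design is a tuple $(\Phi_0,A,a,e_0,\kappa,\delta)$. Here $\Phi_0$ belongs to a fixed countable $\|\cdot\|_0$-dense set of finite-range interactions, $A\in\mathcal A$, and $a,\delta>0$, $\kappa\in(0,1)$ and $e_0$ are rational. We require
\begin{equation}\label{design}
e_-(\Phi_0)<e_0-8\delta/\kappa,\qquad e_0+8\delta/\kappa<e_+(\Phi_0),\qquad (1-\kappa)s_{\Phi_0}(e_0)>a .
\end{equation}
We enumerate the designs in some order.

{\it Scales.} To every integer $\ell\ge\ell_0$, with $\ell_0$ large, we associate
\begin{gather}
\ell_1=\ell^{4d+2p+6},\qquad L=L_\ell=\ell_1\lfloor \ee^{(\log\ell)^2}/\ell_1\rfloor,\qquad T=L^{4d+2p+5},\qquad M_0=T^{8d+4},\label{scales}\\
\nu_\ell=\ell^{-d-p-2},\qquad \eta=L^{-d-p-1},\qquad g=\eta\,(2L^d)^{-1/2}M_0^{-1}.\nonumber
\end{gather}
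Note that $L_{\ell+1}/L_\ell\to1$, and that every power of $\ell$ is $L^{o(1)}$. Divide the cube $\Lambda=[0,L)^d$ into {\it cells} of side $\ell_1$, and the cells into {\it blocks} of side $\ell$. Write the block $b=[0,\ell)^d$ as $b'\cup b''$, with $b''=[0,\lfloor\sqrt\ell\rfloor)^d$ and $b'=b\setminus b''$. Put $D=q^{|b''|}$. Then $D$ grows faster than $\exp(C\log^2L)$ for every $C$.

{\it Layouts.} For each of the first $\ell$ designs we draw $M_0$ independent random layouts, as follows. The cell containing the origin is a {\it battery} cell. Every other cell is, independently, a {\it hole} with probability $1/\ell$, a battery cell with probability $\kappa(1-1/\ell)$, and a {\it core} cell otherwise. Let $\Lambda_B$ and $\Lambda_C$ be the unions of the battery cells and of the core cells, and let $G=\Lambda_B\cup\Lambda_C$. The blocks of $\Lambda_B$ are denoted $b+y_1,\dots,b+y_m$, with $y_1=0$.

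\begin{lemma}\label{layout}
Almost surely, the following holds for each design, uniformly in its layouts, as $\ell\to\infty$.
\begin{itemize}
\item[(i)] $|\Lambda_B|=(\kappa+o(1))|\Lambda|$ and $|\Lambda_C|=(1-\kappa+o(1))|\Lambda|$.
\item[(ii)] Let $G'$ belong to any other layout, of any design, on a scale with $L^{1/2}\le L'\le T^2$. Let $\max(L,L')\le N\le T^4$ and $y\in\T_N$. Then some block of $\Lambda_B$ is disjoint from $G'+y$ in $\T_N$.
\end{itemize}
\end{lemma}

\begin{proof}
There are $L^{d-o(1)}$ cells, so (i) follows from Hoeffding's inequality and the Borel--Cantelli lemma. For (ii), condition on the first layout. The cells of the second have side much larger than $\ell$, but still $L^{o(1)}$. So all but $o(m)$ blocks of $\Lambda_B$ lie outside $\Lambda'+y$ or inside one cell of $\Lambda'+y$. If none lies outside, then $L^{d-o(1)}$ different cells each contain such a block. Each of these cells, with at most one exception, is a hole with probability $1/\ell'=L^{-o(1)}$. The probability of failure is therefore at most $\exp(-L^{d-o(1)})$. The number of cases is polynomial in $L$.
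\end{proof}

We fix layouts with these properties.

{\it Compression.} For a given design and layout let $Q=\one(A_G\le a|\Lambda|)$, a projection on $\h_G$. In each core cell take the spectral subspace of Lemma \ref{thermo}(ii) for $\Phi_0,e_0,\delta$. Choose $J:\h_G\to\h_{\Lambda_C}$ with $J^*J=Q$ and with range in the tensor product of these subspaces. If there is no such operator, put $J=0$. By Lemma \ref{thermo}(iii), $\tr Q\le \ee^{(a+o(1))|\Lambda|}$. So, by \eqref{design} and Lemma \ref{layout}(i), the operator exists for each design once $\ell$ is large.

{\it Labels.} Let $\varphi_+$ and $\varphi_-$ be unit eigenvectors of $H_{b'}(\Phi_0)$ for its largest and smallest eigenvalue. Let $\epsilon_1,\dots,\epsilon_D$ be the product basis of $\h_{b''}$. For phases $z_1,\dots,z_D$ on the unit circle, define the unit vectors
\begin{equation}\label{token}
v^\pm(z)=\varphi_\pm\otimes D^{-1/2}\sum_{i=1}^Dz_i\epsilon_i\in\h_b .
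\end{equation}
A {\it type} consists of a design, one of its layouts, and an integer $c\in\{0,\dots,m\}$. A {\it pattern} of this type is a list $v_1,\dots,v_m$ of vectors \eqref{token} with independent uniform phases, where the sign is $+$ for $j\le c$ and $-$ for $j>c$. A {\it label} $k$ consists of a type and a number $\nu_k$, which is one of the midpoints of $M_0$ equal subintervals of $[-\nu_\ell,\nu_\ell]$. The number $M$ of labels on scale $\ell$ is at most $2L^dM_0^2$.

Draw an independent pattern $v_{k,1},\dots,v_{k,m}$ for every label on every scale. Define an operator on $\h_G=\h_{\Lambda_B}\otimes\h_{\Lambda_C}$ by
\[
S_k\phi=v_{k,1}\otimes\dots\otimes v_{k,m}\otimes J\phi,
\]
where $v_{k,j}$ is placed in the block $b+y_j$. The interaction $\Psi$ consists of all translates, for all $\ell\geq\ell_0$, of a {\it small term} on $b$ and a {\it large term} on $\Lambda$:
\begin{equation}\label{psi}
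\Psi^{\rm s}_\ell=\sum_k\nu_k\sum_j|v_{k,j}\rangle\langle v_{k,j}|,\qquad \Psi^{\rm l}_\ell=g\sum_k(S_k+S_k^*).
\end{equation}

Call the phases on scale $\ell$ {\it good} if any two different vectors $v_{k,j}$ of that scale have a scalar product of modulus at most $1/(M|\Lambda|)$. By Hoeffding's inequality this fails with probability at most $\ee^{-\sqrt D}$. For good phases we have $\|\Psi^{\rm s}_\ell\|\le2\nu_\ell$. All layouts have the block $b$ in their battery, so $\|S_k^*S_{k'}\|\le1/M$ for $k\ne k'$. Hence
\begin{equation}\label{gram}
\Big\|g\sum_{k\in I}(S_k+S_k^*)\Big\|\le3g\sqrt{|I|}\le 3\eta\qquad\text{for every set $I$ of labels.}
\end{equation}
We take $\ell_0$ so large that all scales are good with probability at least $1/2$, and that then
\begin{equation}\label{norm}
\|\Psi\|_p\le\sum_{\ell\ge\ell_0}\big(2\nu_\ell\,\ell^{d+p}+3\eta L^{d+p}\big)\le1 .
\end{equation}
Terms of $\Psi$ which happen to be carried by the same cube are always treated as separate terms.

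\section{Main results}

The following theorems hold for almost every choice of phases that is good on all scales. The exceptional set does not depend on $\Phi$ or $\lambda$. We put $\gamma=9d+4p+11$, and we say that states $\rho_N$ on $\T_N$ have {\it sharp energy} $e$ for an interaction $\Theta$ if $\rho_N(|H_N(\Theta)/n-e|)\to0$.

\begin{theorem}[Zeroth law]\label{zeroth}
Let $\Phi$ be any interaction of finite range, let $\lambda\ne0$, and put $\Theta=\Phi+\lambda\Psi$. Let $A$ be a selfadjoint local observable.
\begin{itemize}
\item[(a)] Let $\rho_N$ be any states with sharp energy $e$ for $\Theta$, and let $\rho_{N,t}$ be their time evolution under $H_N(\Theta)$. If $t_N\ge N^\gamma$, then
\[
\lim_{N\to\infty}\frac1{t_N}\int_0^{t_N}\rho_{N,t}\big(\dist(\overline A,[A]_{\Theta,e})\big)\,dt=0 .
\]
\item[(b)] Let $\psi_N$ be any normalized eigenvectors of $H_N(\Theta)$, with eigenvalues $E_N$ such that $E_N/n\to e$. Then
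\[
\lim_{N\to\infty}\ip{\psi_N}{\dist(\overline A,[A]_{\Theta,e})\psi_N}=0 .
\]
\end{itemize}
\end{theorem}

Here $\dist(\overline A,\cdot)$ is defined by the spectral theorem. Thus (a) says that, at most times, a measurement of $\overline A$ gives a nearly thermal value with probability close to one. The initial state may be pure and inhomogeneous, and it may depend on $\Psi$. If the vectors in (b) are also eigenvectors of the translations, then $\ip{\psi_N}{A\psi_N}=\ip{\psi_N}{\overline A\psi_N}$. In that case the local observable $A$ itself has a thermal expectation value in the limit.

Next, let $u\mapsto\Phi_u$, $u\in[0,1]$, be a $C^1$ path of interactions of bounded range, and put $\Theta_u=\Phi_u+\lambda\Psi$. Fix an entropy $s_*$ that lies above the ground state entropies:
\[
s_{\Theta_u}(e_-(\Theta_u))<s_*<\log q\qquad\text{for all }u .
\]
The function $s_{\Theta_u}$ increases strictly until it reaches $\log q$, at the energy of the tracial state. On this positive temperature branch there is a unique $e(u)$ with $s_{\Theta_u}(e(u))=s_*$. The curve $e(u)$ is the {\it adiabat}. It is continuous by Lemma \ref{thermo}(i).

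\begin{theorem}[Quasi-static processes are reversible]\label{adiab}
Let $\lambda\ne0$ and $t_N\ge N^\gamma$. Let $\rho_N$ have sharp energy $e(0)$ for $\Theta_0$. Let $\rho_N(u)$ be the state at time $ut_N$ under the time-dependent Hamiltonian $H_N(\Theta_{t/t_N})$. Then, for every $u\in[0,1]$, the states $\rho_N(u)$ have sharp energy $e(u)$ for $\Theta_u$. Moreover, for every selfadjoint local $A$,
\[
\lim_{N\to\infty}\int_0^1\rho_N(u)\big(\dist(\overline A,[A]_{\Theta_u,e(u)})\big)\,du=0 .
\]
\end{theorem}

In particular, the work done in a slow cycle is $o(n)$. No smoothness of the equation of state is assumed. The duration is polynomial in $N$, whereas the mean level spacing is exponentially small in $n$.

Since $p>d$, the interaction $\Theta=\Phi+\lambda\Psi$ generates a dynamics $\alpha_t$ of the infinite system [NOS].

\begin{theorem}[The infinite system]\label{infinite}
Let $\Phi$ have finite range, let $\lambda\neq0$, and let $\omega\in\mathcal S$ be invariant under $\alpha_t$. Then almost every component $\omega'$ in the ergodic decomposition of $\omega$ belongs to $\Eq(\Theta,e_\Theta(\omega'))$. In particular, for every $\omega_0\in\mathcal S$, all limit points of $t^{-1}\int_0^t\omega_0\circ\alpha_{t'}\,dt'$, as $t\to\infty$, are mixtures of equilibrium states.
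\end{theorem}

All three theorems follow from one operator inequality. For a given design put
\[
f_1(e)=(1-|e-e_0|/\delta)_+,\qquad f_2(\xi)=\min(1,(a-\xi)_+),
\]
\[
O_\ell(\Theta)=\re\big[f_1(H_\Lambda(\Theta)/|\Lambda|)\,f_2(A_\Lambda/|\Lambda|)\big].
\]
This observable detects that $\Lambda$ has energy density near $e_0$ but too little entropy. Let $h(t)=\sqrt{2/T}\sin(\pi t/T)$ for $t\in[0,T]$, and $h(t)=0$ otherwise. Let $\Theta^{R}$ denote $\Theta$ without its terms of diameter $\ge R$. For $r\in\mathbb N$, let $\mathcal K_r$ be the compact set of pairs $(\Phi,\lambda)$ such that $\Phi$ has range at most $r$, $\|\Phi\|_0\le r$, and $1/r\le|\lambda|\le r$.

\begin{theorem}\label{main}
For every design and every $r$ there are numbers $\varepsilon_\ell\to0$ such that
\begin{equation}\label{mainest}
\int h(t)^2\,\ee^{itH}\,\overline{O_\ell(\Theta)}\,\ee^{-itH}\,dt\le\varepsilon_\ell,\qquad H=H_N(\Theta^{T^2}),
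\end{equation}
whenever $L\le N\le T^4$, $(\Phi,\lambda)\in\mathcal K_r$, and $\Theta=\Phi+\lambda\Psi$ satisfies $\|\Theta-\Phi_0\|_0\le\delta/2$.
\end{theorem}

The proof of Theorem \ref{main} is given in Section \ref{mainproof}.

\section{Proof of Theorems \ref{zeroth}, \ref{adiab} and \ref{infinite}}

\subsection{Mechanism of the proof}

We first explain informally why \eqref{mainest} holds. A region with too little entropy can be compressed into the core without changing its energy density. The operator $S_k$ does this, and it fills the vacated battery with a random pattern. Each such event makes the state depend on the phases of one more label. A system of $n$ spins can store only a limited amount of this information (Proposition \ref{influence}). So the golden rule rate of these events must be small when averaged over a long time (Proposition \ref{upper}).

On the other hand, this rate is bounded below whenever $O_\ell$ has a positive expectation (Proposition \ref{lower}). In [FM] the corresponding positivity comes from a golden rule condition on the free field. Here it is supplied by the small terms. They shift the energy of a new pattern by $\lambda\nu_km$, which is much more than its energy uncertainty. Hence some labels are in resonance, whatever the fine structure of the spectrum. The holes ensure that the other large terms cannot erase a whole pattern in one step.

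The passage from \eqref{mainest} to the three theorems rests on the following observation.

\begin{lemma}\label{cover}
If $\omega\in\mathcal S$ and $\omega\notin\Eq(\Theta,e_\Theta(\omega))$, then there is a design with $\|\Theta-\Phi_0\|_0<\delta/2$ and $f_1(e_\Theta(\omega))f_2(\omega(A))>0$.
\end{lemma}

\begin{proof}
The energy $e=e_\Theta(\omega)$ is interior, and $s(\omega)<s_\Theta(e)$. By Lemma \ref{thermo}(iii) there are $A$ and $a$ with $\omega(A)<a<s_\Theta(e)$. Choose $\kappa$ small, then $\delta$ small, and then $(\Phi_0,e_0)$ close to $(\Theta,e)$. Conditions \eqref{design} hold by Lemma \ref{thermo}(i).
\end{proof}

\subsection{Proof of Theorem \ref{zeroth}}

We treat a general path $\Theta_u$ and arbitrary initial states. Theorem \ref{zeroth} is the case of a constant path. It suffices to show that every sequence of values of $N$ has a subsequence along which the assertions hold.

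For local $A$ and $A'$ we have $\|[\overline A,\overline{A'}]\|=O(1/n)$. So the sequences $\overline A$ generate a commutative $C^*$-algebra modulo null sequences, as in [RW]. Each character $\chi$ of this algebra defines an element $A\mapsto\chi(\overline A)$ of $\mathcal S$. Hence, along a subsequence, there is a measurable family of probability measures $\mu_u$ on $\mathcal S$ such that
\begin{equation}\label{young}
\int_0^1\phi(u)\,\rho_N(u)(\overline{A_1}\cdots\overline{A_j})\,du\ \longrightarrow\ \int_0^1\phi(u)\int\omega(A_1)\cdots\omega(A_j)\,d\mu_u(\omega)\,du
\end{equation}
for all $\phi\in L^1[0,1]$ and all local $A_1,\dots,A_j$. By norm approximation, \eqref{young} extends to products of continuous functions of the $\overline{A_i}$ and of $H_N(\Theta_u)/n$, with bounded measurable dependence on $u$. The operator $H_N(\Theta_u)/n$ corresponds to the function $e_{\Theta_u}(\omega)$.

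We claim that
\begin{equation}\label{support}
\omega\in\Eq(\Theta_u,e_{\Theta_u}(\omega))\qquad\text{for almost every $u$ and $\mu_u$-almost every $\omega$.}
\end{equation}
Given $N$, choose $\ell$ with $L_\ell\le N<L_{\ell+1}$. Then $L/N\to1$, and the truncation in \eqref{mainest} has no effect. Fix a design, and let $\phi\ge0$ be continuous with compact support in $\{u\in(0,1):\|\Theta_u-\Phi_0\|_0<\delta/2\}$. During the time interval $[ut_N,ut_N+T]$, the true evolution differs in norm from the one generated by $H_N(\Theta_u)$ by $O(nT^2/t_N)=O(1/N)$. So \eqref{mainest} gives
\[
\int h(t)^2\,\rho_N(u+t/t_N)\big(\overline{O_\ell(\Theta_u)}\big)\,dt\le o(1),
\]
uniformly on the support of $\phi$. Since $L/N\to1$, the operator $\overline{O_\ell(\Theta_u)}$ is within $o(1)$ of $\re[f_1(H_N(\Theta_u)/n)f_2(\overline A)]$. Multiply by $\phi(u)$, integrate, and use $T/t_N\to0$. We obtain
\[
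\int\phi(u)\int f_1(e_{\Theta_u}(\omega))f_2(\omega(A))\,d\mu_u(\omega)\,du\le0 .
\]
The integrand is non-negative, and there are countably many designs. So Lemma \ref{cover} yields \eqref{support}.

For a constant path the energy distribution is conserved, so $e_\Theta(\omega)=e$ almost everywhere. Then $\dist(\omega(A),[A]_{\Theta,e})=0$ almost everywhere, and (a) follows from \eqref{young}. Part (b) is (a) for stationary states. \qed

\subsection{Proof of Theorem \ref{adiab}}

Let $\dot\Phi_u$ be the derivative of the path. We have $\|[H_N(\Theta_u),H_N(\dot\Phi_u)]\|=O(n)$. Hence, for every polynomial $f$,
\[
\frac{d}{du}\,\rho_N(u)\big(f(H_N(\Theta_u)/n)\big)=\rho_N(u)\big(f'(H_N(\Theta_u)/n)\,H_N(\dot\Phi_u)/n\big)+O(1/n).
\]
By the Arzel\`a--Ascoli theorem, along a further subsequence the distribution of $H_N(\Theta_u)/n$ converges for every $u$ to a measure $\pi_u$, which is weakly continuous in $u$. For almost every $u$, $\pi_u$ is the law of $e_{\Theta_u}$ under $\mu_u$.

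Let $\omega_{u,e}$ be the barycenter of $\mu_u$ conditioned on $e_{\Theta_u}=e$. The sets $\Eq(\Theta_u,e)$ are closed and convex. So \eqref{support} gives $\omega_{u,e}\in\Eq(\Theta_u,e)$ for $du\,d\pi_u$-almost all $(u,e)$. The last displayed identity and \eqref{young} show that
\[
\partial_u\pi_u+\partial_e(V\pi_u)=0,\qquad V(u,e)=e_{\dot\Phi_u}(\omega_{u,e}).
\]

We use the superposition principle [AGS, Theorem 8.2.1]. It states that a weakly continuous family of probability measures solving the continuity equation with a bounded Borel field $V$ is the family of marginals of a probability measure on absolutely continuous solutions of $\zeta'(u)=V(u,\zeta(u))$. By Fubini's theorem, almost every such curve satisfies $\omega_{u,\zeta(u)}\in\Eq(\Theta_u,\zeta(u))$ for almost every $u$. It also satisfies $\zeta(0)=e(0)$.

Consider such a curve on an interval where $\zeta(u)$ is interior. By Lemma \ref{thermo}(i), the function $\Sigma(u)=s_{\Theta_u}(\zeta(u))$ is locally Lipschitz there. For almost every $u$, with $\omega=\omega_{u,\zeta(u)}$, we have $\zeta(u+t)=e_{\Theta_{u+t}}(\omega)+o(|t|)$. Therefore
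\[
\Sigma(u+t)\ge s_{\Theta_{u+t}}\big(e_{\Theta_{u+t}}(\omega)\big)-o(|t|)\ge s(\omega)-o(|t|)=\Sigma(u)-o(|t|).
\]
This holds for both signs of $t$, so $\Sigma'=0$ almost everywhere. It follows that the closed set $\{u:\zeta(u)=e(u)\}$ is also open, and hence equals $[0,1]$.

Thus $\pi_u$ is the point mass at $e(u)$, which is the first assertion. The second follows from \eqref{support} and \eqref{young}. \qed

\subsection{Proof of Theorem \ref{infinite}}

Fix a design with $\|\Theta-\Phi_0\|_0<\delta/2$, and put $O=O_\ell(\Theta)$, $R=T^2$ and $N=T^4$. Let $\alpha^R_t$ be the dynamics of $\Theta^R$. For a local observable $A'$ at distance $\Delta>0$ from $\Lambda$, the Lieb--Robinson iteration [LR, NOS] gives
\[
\|[\alpha_t^R(O),A']\|\le2|\Lambda|\,\|A'\|\sum_{j\ge\Delta/R}\frac{(2\|\Theta\|_d|t|)^j}{j!}.
\]
For $|t|\le T$, $\Delta\ge RTL$ and large $\ell$, this is at most $|\Lambda|\|A'\|2^{-\Delta/R}$.

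Duhamel's formula now has two consequences for $|t|\le T$. First,
\[
\|\alpha_t(O)-\alpha^R_t(O)\|\le CT(RTL)^dR^{-p}+o(1)=o(1).
\]
Second, identify $\T_N$ with the cube $[0,N)^d$, and let $H=H_N(\Theta^R)$. If $\Lambda+x$ lies in this cube at distance at least $2RTL$ from its boundary, then $\|\alpha^R_t(\tau_xO)-\ee^{itH}\tau_x(O)\ee^{-itH}\|=o(1)$. This applies to a fraction $1-o(1)$ of the points $x$.

We evaluate \eqref{mainest} in the restriction of $\omega$ to the cube. As $\omega$ is invariant in space and time, we get $\omega(O_\ell(\Theta))\le o(1)$. By the mean ergodic theorem, $\omega(O_\ell(\Theta))$ converges to $\int f_1(e_\Theta(\omega'))f_2(\omega'(A))\,d\mu(\omega')$, where $\mu$ is the ergodic decomposition of $\omega$. So this integral vanishes, and Lemma \ref{cover} gives the claim. The last sentence of the theorem follows because limit points of time averages are invariant. \qed

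\section{Proof of Theorem \ref{main}}\label{mainproof}

Fix a design and $r$. Constants $C$ and errors $o(1)$, as $\ell\to\infty$, may depend on these and on $d,p,q$, but on nothing else. We call a quantity {\it negligible} if it is $O(L^{-j})$ for every $j$. The numbers $T,M,n$ are bounded by powers of $L$, and $D^{-1/2}$ is negligible. We put $\varepsilon=1/T$ and $\nu_*=|\lambda|\nu_\ell$.

Fix $N\in[L,T^4]$, $(\Phi,\lambda)\in\mathcal K_r$, and good phases on all scales other than $\ell$. Let $\Theta'$ be $\Theta$ without the terms of scale $\ell$, and assume that $\|\Theta'-\Phi_0\|_0\le\delta$. The phases $z$ of scale $\ell$ remain independent and uniform, and $\E$ denotes the expectation over them. The observable $O=O_\ell(\Theta')$ does not depend on $z$. With $H=H(z)$ as in \eqref{mainest}, define
\[
\sX=\int h(t)^2\ee^{itH}\overline O\ee^{-itH}dt,\qquad\theta=Ln,\qquad F=\ee^{\theta\sX/2},\qquad Z=q^{-n}\,\E\tr F^2 .
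\]
Then $\|\sX\|\le1$ and $Z\ge\ee^{-\theta}$.

Let $\mathfrak h$ be the Hilbert space of functions of $z$ with values in the operators on $\h_{\T_N}$, with squared norm $q^{-n}\E\tr(F^*F)$. Operators act on $\mathfrak h$ by left multiplication, unless we say otherwise. The unit vectors
\[
\Omega(t)=Z^{-1/2}\ee^{-itH}F\in\mathfrak h
\]
describe the evolution of a state that is strongly biased towards large values of $\sX$. Our aim is to prove that
\begin{equation}\label{goal}
\int h(t)^2\ip{\Omega(t)}{\overline O\,\Omega(t)}\,dt\le o(1).
\end{equation}

For each label $k$ of scale $\ell$ we write
\[
H=K_k+\lambda\nu_k\sP_k+\lambda g(\sS_k+\sS_k^*),\qquad \sP_k=\sum_{j,y}\tau_y|v_{k,j}\rangle\langle v_{k,j}|,\qquad\sS_k=\sum_x\tau_x(S_k),
\]
where $x$ and $y$ run over $\T_N$. The operator $K_k$ does not depend on the phases of $k$. Let $\E_k$ be the average over these phases. It is an orthogonal projection on $\mathfrak h$.

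\subsection{The state depends on few labels}

The next quantity is the total influence of the Efron--Stein decomposition [ES]. Treating the random parameters as a quantum memory is an idea related to [Zh].

\begin{proposition}\label{influence}
For $|t|\le T$ and large $\ell$, we have $\sum_k\|(1-\E_k)\Omega(t)\|^2\le6\theta$.
\end{proposition}

\begin{proof}
The monomials in the phases, with integer exponents, form an orthonormal basis of functions of $z$. Let $\mathcal N_+$ count the phases that have a positive exponent, and $\mathcal N_-$ those that have a negative one. Then
\[
\sum_k(1-\E_k)\le\min(\mathcal N_+,M)+\min(\mathcal N_-,M).
\]
Put $W=2^{\min(\mathcal N_+,M)}$. For an operator-valued function $A$ of $z$, let $\mathcal R(A)$ be {\it right} multiplication by $A$ on $\mathfrak h$, and let $\mathcal R_W(A)=W\mathcal R(A)W^{-1}$. We show that right multiplication by $H$ almost commutes with $W$.

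Let $v$ be one of the vectors $v_{k,j}$, with phases $z_1,\dots,z_D$. Let $o\in\h_b$ be a fixed unit vector, and let $U=|v\rangle\langle o|$ act in some translate of $b$. Multiplication by $z_i$ is the sum of two operators. One of them, $t_i$, raises the exponent of $z_i$ from $0$ to $1$. The other commutes with $\mathcal N_+$. Hence
\[
\mathcal R_W(U)-\mathcal R(U)=D^{-1/2}\sum_i\one(\mathcal N_+\le M)\,t_i\,\mathcal R_i,\qquad\mathcal R_i=\mathcal R(|\varphi_\pm\otimes\epsilon_i\rangle\langle o|).
\]
We have $\sum_it_it_i^*\le\mathcal N_+$. By cyclicity of the trace, $\sum_i\mathcal R_i^*\mathcal R_i\le1$. The Cauchy--Schwarz inequality therefore gives
\[
\|\mathcal R_W(U)-\mathcal R(U)\|\le\sqrt{M/D}.
\]
The same bound holds for $U^*$, as one sees by taking adjoints and replacing $W$ by $W^{-1}$.

The part of $H$ that depends on $z$ is a sum of polynomially many terms with bounded coefficients. Each term is a product of at most $|\Lambda|$ factors $U$ or $U^*$ and of contractions independent of $z$. So $\|\mathcal R_W(H)-\mathcal R(H)\|$ is negligible. Since $\mathcal R(H)$ is selfadjoint, it follows that $\|\mathcal R_W(\ee^{itH})\|\le\sqrt2$ for $|t|\le T$. Consequently $\|\mathcal R_W(\sX)\|\le2$ and $\|\mathcal R_W(F)\|\le\ee^\theta$.

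Applying these operators to the constant function $\one=W\one$, we obtain $\|W\Omega(t)\|^2\le2\ee^{3\theta}$. By Jensen's inequality, $\min(\mathcal N_+,M)$ has expectation at most $3\theta$ in $\Omega(t)$. The pointwise adjoint is an antiunitary map of $\mathfrak h$ that exchanges $\mathcal N_+$ and $\mathcal N_-$. The same argument, applied to $F\ee^{itH}$, thus gives the same bound for $\mathcal N_-$.
\end{proof}

\subsection{Upper bound on the golden rule rates}

For a type $\mathsf t$, take a {\it fresh} pattern of that type, with new independent phases $w$. Let $\sP_{\mathsf t}$ and $\sS_{\mathsf t}$ be built from it in the same way as $\sP_k$ and $\sS_k$. For fixed $z$, for $E\in\mathbb R$, and for a vector $\psi$ in $\h_{\T_N}$ tensored with an auxiliary space, put
\begin{equation}\label{rate}
\fq_{\mathsf t}(E,\psi)=\varepsilon\int_{-\nu_*}^{\nu_*}\big\|(H+\nu\sP_{\mathsf t}-E-i\varepsilon)^{-1}\sS_{\mathsf t}\psi\big\|^2\,d\nu .
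\end{equation}
The norm includes the average over $w$. We apply this to the approximate eigenvectors
\[
\psi_E=(2\pi)^{-1/2}\int h(t)\ee^{iEt}\Omega(t)\,dt,\qquad \psi_E'=(H-E)\psi_E .
\]
Integration by parts shows that $\psi'_E$ is given by the same formula with $-ih'$ in place of $h$. By Plancherel's theorem, for every bounded operator $A$ on $\mathfrak h$,
\begin{equation}\label{planch}
\int\ip{\psi_E}{A\psi_E}\,dE=\int h(t)^2\ip{\Omega(t)}{A\Omega(t)}\,dt .
\end{equation}
The same identity holds with $\psi'_E$ and $h'$. Note that $\int h^2=1$ and $\int h'^2=\pi^2\varepsilon^2$.

\begin{proposition}\label{upper}
For large $\ell$,
\[
\frac1{M_0}\sum_{\mathsf t}\int\E\,\fq_{\mathsf t}(E,\psi_E)\,dE\le Cn\varepsilon L^{3d+2p+3}.
\]
\end{proposition}

\begin{proof}
Write $\psi=\psi_E$, $\psi'=\psi'_E$ and $\zeta=E+i\varepsilon$, and put
\[
d_k=\|(1-\E_k)\psi\|+T\|(1-\E_k)\psi'\|.
\]
Proposition \ref{influence} and \eqref{planch} give $\int\sum_kd_k^2\,dE\le C\theta$. By \eqref{scales} we have $4|\lambda|gn\le\varepsilon$.

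Let $\Pi_k\le1-\E_k$ be the projection onto the monomials of total degree one in the phases of $v_{k,1}$. It commutes with $K_k$ and $\sP_k$, and $\Pi_k(\sS_k+\sS_k^*)\E_k=\sS_k\E_k$. Let $R_k=(K_k+\lambda\nu_k\sP_k-\zeta)^{-1}$. Applying $R_k\Pi_k$ to the equation $(H-\zeta)\psi=\psi'-i\varepsilon\psi$, we find
\[
\lambda gR_k\sS_k\E_k\psi=-\Pi_k\psi+R_k\Pi_k(\psi'-i\varepsilon\psi)-\lambda gR_k\Pi_k(\sS_k+\sS_k^*)(1-\E_k)\psi .
\]
Hence $|\lambda|g\|R_k\sS_k\E_k\psi\|\le3d_k$.

Let $\mathsf t$ be the type of $k$, and put $\phi=(K_k+\lambda\nu_k\sP_{\mathsf t}-\zeta)^{-1}\sS_{\mathsf t}\E_k\psi$. The fresh pattern has the same law as the pattern of $k$, and neither $K_k$ nor $\E_k\psi$ depends on the latter. So $\|\phi\|=\|R_k\sS_k\E_k\psi\|$.

The vector $\phi$ does not depend on the phases of $k$, and $\E_k|v_{k,j}\rangle\langle v_{k,j}|\le1/D$. Therefore $\|\sP_k\phi\|\le nmD^{-1/2}\|\phi\|$, and so $\|(H-K_k)\phi\|\le\varepsilon\|\phi\|$. Put $R_{\mathsf t}(\nu)=(H+\nu\sP_{\mathsf t}-\zeta)^{-1}$. Then
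\[
R_{\mathsf t}(\lambda\nu_k)\sS_{\mathsf t}\psi=\phi-R_{\mathsf t}(\lambda\nu_k)(H-K_k)\phi+R_{\mathsf t}(\lambda\nu_k)\sS_{\mathsf t}(1-\E_k)\psi ,
\]
which gives $|\lambda|g\|R_{\mathsf t}(\lambda\nu_k)\sS_{\mathsf t}\psi\|\le7d_k$.

If $|\nu-\lambda\nu_k|\le\nu_*/M_0$, then $|\nu-\lambda\nu_k|\,\|\sP_{\mathsf t}\|\le\varepsilon$. In that case the resolvent identity gives $\|R_{\mathsf t}(\nu)\chi\|\le2\|R_{\mathsf t}(\lambda\nu_k)\chi\|$ for every $\chi$. Thus
\[
\sum_{\mathsf t}\E\,\fq_{\mathsf t}(E,\psi_E)\le\frac{C\varepsilon}{g^2M_0}\sum_kd_k^2 .
\]
Now integrate over $E$, and insert $g^2M_0^2=L^{-3d-2p-2}/2$ and $\theta=Ln$.
\end{proof}

\subsection{Lower bound on the golden rule rates}

\begin{proposition}\label{lower}
Let $z$ be good, and fix a layout of our design. Write $\fq_c$ for the rate \eqref{rate} of the type given by this layout and by $c$. For all $E$ and $\psi$, with $\psi'=(H-E)\psi$,
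\[
\ip{\psi}{\overline O\psi}\le o(1)\big(\|\psi\|^2+\|\psi'\|^2\big)+\frac{L^{d+1}}n\sum_{c=0}^m\fq_c(E,\psi).
\]
\end{proposition}

The proof occupies the rest of this subsection.

\subsubsection{Spectral averaging}

Averaging over the strength of a positive perturbation is a familiar way to bound spectral densities from above [SW]. We need a bound from below.

\begin{lemma}\label{avg}
Let $H$ and $\sP\ge0$ be bounded selfadjoint operators. Put $R(\nu)=(H+\nu\sP-E-i\varepsilon)^{-1}$ and $\|\chi\|_-=\|(\sP+\varepsilon/\nu_*)^{-1/2}\chi\|$. Then, for all vectors $\chi$ and $\chi'$,
\[
|\ip{\chi}{\chi'}|\le\Big(\varepsilon\int_{-\nu_*}^{\nu_*}\|R(\nu)\chi\|^2d\nu\Big)^{1/2}\ip{\chi'}{\sP\chi'}^{1/2}+\frac2{\nu_*}\|\chi\|_-\big(\|(H-E)\chi'\|_-+\varepsilon\|\chi'\|_-\big).
\]
\end{lemma}

\begin{proof}
The resolvent $R(\nu)$ is analytic for $\im\nu\le0$. If $-\nu_*\le\im\nu<0$, then
\[
-\im(H+\nu\sP-E-i\varepsilon)\ge|\im\nu|\,(\sP+\varepsilon/\nu_*).
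\]
It follows that $|\ip{\chi_1}{R(\nu)\chi_2}|\le\|\chi_1\|_-\|\chi_2\|_-/|\im\nu|$.

Let $k(\nu)=1-\nu^2/\nu_*^2$, and define
\[
\Gamma=\int_{-\nu_*}^{\nu_*}k(\nu)\im R(\nu)\,d\nu=\varepsilon\int_{-\nu_*}^{\nu_*} k(\nu)R(\nu)^*R(\nu)\,d\nu\ge0 .
\]
Deform the integral of $kR$ to the lower half of the circle $|\nu|=\nu_*$, on which $|k(\nu)|=2|\im\nu|/\nu_*$. This gives
\[
\ip{\sP\chi'}{\Gamma\sP\chi'}\le2\pi\|\sP\chi'\|_-^2\le2\pi\ip{\chi'}{\sP\chi'}.
\]
On the same half circle we have $R(\nu)\sP\chi'=\nu^{-1}\big(\chi'-R(\nu)(H-E-i\varepsilon)\chi'\big)$, and $\int k(\nu)\,d\nu/\nu=i\pi$. Treating $R(\nu)^*$ in the same way on the upper half circle, we obtain
\[
|\ip{\chi}{\Gamma\sP\chi'}-\pi\ip{\chi}{\chi'}|\le\frac{2\pi}{\nu_*}\|\chi\|_-\big(\|(H-E)\chi'\|_-+\varepsilon\|\chi'\|_-\big).
\]
The Cauchy--Schwarz inequality for the form $\Gamma$ completes the proof.
\end{proof}

\subsubsection{Properties of a fresh pattern}

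Fix $c$. Let $v_1,\dots,v_m$ be the fresh pattern, and put $P_{j,y}=\tau_y|v_j\rangle\langle v_j|$ and $\sP=\sum_{j,y}P_{j,y}$. Let $U_x$ be the isometry that inserts the pattern into $\Lambda_B+x$. It maps vectors on the complement of $\Lambda_B+x$ to functions of $w$.

The operator $\sP_x=\sum_jP_{j,x+y_j}$ is a sum of $m$ commuting projections, and $\sum_x\sP_x\le\sP$. If an operator independent of $w$ leaves at least $\mu$ blocks of $\Lambda_B+x$ untouched, then it maps $\Ran U_x$ into $\Ran\one(\sP_x\ge\mu)$.

\begin{lemma}\label{fresh}
\begin{itemize}
\item[(i)] If $y\ne x+y_j$, then $\|P_{j,y}U_x\|^2\le2/D$. Consequently $\sP U_x-mU_x$ is negligible, and so is $U_x^*U_{x'}$ for $x\ne x'$.
\item[(ii)] Let $\Pi$ be a projection on $\h_X$, independent of $w$, where $X$ contains a block of $\Lambda_B+x$. Then $\|\Pi U_x\|^2\le\operatorname{rank}\Pi/D$.
\item[(iii)] If $\xi_x\in\Ran\one(\sP_x\ge\mu)$ for all $x$, then $\|\sum_x\xi_x\|_-^2\le\mu^{-1}\sum_x\|\xi_x\|^2$.
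\end{itemize}
\end{lemma}

\begin{proof}
(i) Condition on the other vectors of the pattern, and put $y'=x+y_j$. Let $I_{i,i'}$ be the operator that inserts $\varphi_\pm\otimes\epsilon_{i'}$ in $b+y'$ and then takes the partial scalar product with $\varphi_\pm\otimes\epsilon_i$ in $b+y$. The functions $1$ and $\bar w_iw_{i'}$, $i\ne i'$, are orthonormal. So, for a vector $\phi$ on the complement of $b+y'$, we have to bound
\[
D^{-2}\Big(\sum_{i\ne i'}\|I_{i,i'}\phi\|^2+\Big\|\sum_iI_{i,i}\phi\Big\|^2\Big).
\]
The first sum is at most $D\|\phi\|^2$.

In the second, the sum over $i$ inserts a configuration in $b''+y'$ and requires the same configuration to appear in $b''+y$. Translation by $y-y'\ne0$ has no cycle inside $b''+y'$. So exactly one configuration is compatible with a given configuration outside, and the sum is a permutation of tensor factors. Including the vectors $\varphi_\pm$, we get $\|\sum_iI_{i,i}\|\le1$. This proves the bound. For the last claim use $U_x=P_{1,x}U_x$.

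(ii) The average of $|v_j\rangle\langle v_j|$ is at most $1/D$, and a partial trace of $\Pi$ has norm at most $\operatorname{rank}\Pi$.

(iii) For every $\phi$,
\[
\Big|\sum_x\ip{\phi}{\xi_x}\Big|\le\mu^{-1/2}\sum_x\|\sP_x^{1/2}\phi\|\,\|\xi_x\|\le\mu^{-1/2}\|\sP^{1/2}\phi\|\Big(\sum_x\|\xi_x\|^2\Big)^{1/2}.
\]
Take $\phi=(\sP+\varepsilon/\nu_*)^{-1}\sum_x\xi_x$.
\end{proof}

\subsubsection{Choice of the test vectors}

Call a term of $\Theta$ {\it short} if its diameter is less than $L^{1/2}$, and {\it long} otherwise. Let $H^0$ be the sum of the short terms of $H$. For $X\subset\Z^d$, let $H^0_X$ be the sum of the short terms inside $X$. We put
\[
\sigma=|\Lambda|/\ell_1 .
\]

By the choice of $J$, and since $\|\Theta-\Phi_0\|_0\le\delta+o(1)$, we have
\[
\|(H^0_{\Lambda_C}-e_0|\Lambda_C|)J\|\le(2\delta+o(1))|\Lambda| .
\]
Let $\Pi_C$ be the spectral projection of $H^0_{\Lambda_C}$ for the interval with center $e_0|\Lambda_C|$ and radius $5\delta|\Lambda|$. Then $\|(1-\Pi_C)J\|\le1/2$, so $J^*\Pi_CJ\ge\frac34Q$. Taking the inverse on $\Ran Q$, we define
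\[
Y=\Pi_CJ\,(J^*\Pi_CJ)^{-1}f_2(A_G/|\Lambda|)\,f_1(H_G^0/|\Lambda|).
\]
Then $\|Y\|\le2$ and $Y^*J=f_1(H_G^0/|\Lambda|)f_2(A_G/|\Lambda|)$. The holes have volume $o(|\Lambda|)$, and $f_1,f_2$ are continuous. Therefore
\begin{equation}\label{YJ}
\|\re(Y^*J)-O\|=o(1).
\end{equation}

We decompose $Y$ according to the energy it removes. Let $N_G=\lfloor H^0_G/\sigma\rfloor$ and $N_C=\lfloor H^0_{\Lambda_C}/\sigma\rfloor$. For $\alpha\in\Z$ put
\[
Y_\alpha=\sum_{j\in\Z}\one(N_C=j-\alpha)\,Y\,\one(N_G=j).
\]
These are the Fourier coefficients of $\vartheta\mapsto \ee^{-i\vartheta N_C}Y\ee^{i\vartheta N_G}$, and $Y=\sum_\alpha Y_\alpha$. Parseval's identity gives
\begin{equation}\label{bohr}
\sum_\alpha\|Y_\alpha\phi\|^2\le4\|\phi\|^2,\qquad\sum_\alpha\big\|\big((H^0_{\Lambda_C}+\sigma\alpha)Y_\alpha-Y_\alpha H^0_G\big)\phi\big\|^2\le16\sigma^2\|\phi\|^2 .
\end{equation}
If $Y_\alpha\ne0$, the two energy windows in $Y$ force
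\begin{equation}\label{window}
\big|\sigma\alpha/|\Lambda_B|-e_0\big|\le6\delta/\kappa+o(1).
\end{equation}
From now on we consider only these values of $\alpha$. There are at most $C\ell_1$ of them.

Averaged over $w$, the fresh pattern is a product state over the blocks of $\Lambda_B$. Let $\bar H_c$ be the mean of $H^0_{\Lambda_B}$ in this state. Two terms are uncorrelated unless they meet a common block. So the variance is at most $Cm\ell^{2d}\le\sigma^2$, that is,
\begin{equation}\label{var}
\|\tau_x(H^0_{\Lambda_B}-\bar H_c)U_x\|\le\sigma .
\end{equation}
By the choice of $\varphi_\pm$,
\[
\bar H_0\le|\Lambda_B|\big(e_-(\Phi_0)+\delta+o(1)\big),\qquad\bar H_m\ge|\Lambda_B|\big(e_+(\Phi_0)-\delta-o(1)\big).
\]
Also $|\bar H_{c+1}-\bar H_c|\le C\ell^d\le\sigma$. In view of \eqref{design} and \eqref{window}, for each $\alpha$ we can choose $c=c(\alpha)$ with $|\bar H_c-\sigma\alpha|\le\sigma$. With the fresh pattern of this type, define
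\[
\chi_\alpha=\sS_{\mathsf t}\psi=\sum_xU_x\tau_x(J)\psi,\qquad\chi'_\alpha=\sum_xA_{x,\alpha}\psi,\qquad A_{x,\alpha}=U_x\tau_x(Y_\alpha).
\]
Lemma \ref{fresh}(i) and \eqref{YJ} give
\begin{equation}\label{overlap}
\re\sum_\alpha\ip{\chi'_\alpha}{\chi_\alpha}=n\ip{\psi}{\overline O\psi}+o(1)\,n\|\psi\|^2,\qquad\ip{\chi'_\alpha}{\sP\chi'_\alpha}\le Cmn\|\psi\|^2 .
\end{equation}
Lemma \ref{fresh}(iii) gives
\begin{equation}\label{minus}
\|\chi_\alpha\|_-+\|\chi'_\alpha\|_-\le C\sqrt{n/m}\,\|\psi\| .
\end{equation}

\subsubsection{The test vectors are nearly on the energy shell}

We have $(H-E)A_{x,\alpha}\psi=[H,A_{x,\alpha}]\psi+A_{x,\alpha}\psi'$. We split this vector into three parts $\xi^1_{x,\alpha}+\xi^2_{x,\alpha}+\xi^3_{x,\alpha}$.

{\it Short terms.} Let $\xi^1_{x,\alpha}=[H^0,A_{x,\alpha}]\psi$. Terms disjoint from $G+x$ cancel in the commutator. So
\[
[H^0,A_{x,\alpha}]=\tau_x(H^0_{\Lambda_B}-\bar H_c)A_{x,\alpha}+U_x\tau_x\big((H^0_{\Lambda_C}+\bar H_c)Y_\alpha-Y_\alpha H^0_G\big)+\partial_1A_{x,\alpha}-A_{x,\alpha}\partial_2 .
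\]
Here $\partial_1$ and $\partial_2$ are sums of short terms that meet a cell of $G+x$ without being contained in it. Since $\|\Theta\|_1\le C$, we have $\|\partial_i\|\le C|\Lambda|/\ell_1=C\sigma$. By \eqref{bohr} and \eqref{var},
\[
\sum_\alpha\|\xi^1_{x,\alpha}\|^2\le C\sigma^2\|\psi\|^2 .
\]
A short term touches at most $m/2$ blocks, so $\xi^1_{x,\alpha}\in\Ran\one(\sP_x\ge m/2)$. Lemma \ref{fresh}(iii) and the Cauchy--Schwarz inequality in $\alpha$ give
\begin{equation}\label{xi1}
\sum_\alpha\Big\|\sum_x\xi^1_{x,\alpha}\Big\|_-\le C\sqrt{\ell_1}\,\sigma\sqrt{n/m}\,\|\psi\| .
\end{equation}

{\it Long terms.} By \eqref{norm}, the long terms that meet $\Lambda+x$ have total norm at most $CL^{d-p/2}\le C/L$. By \eqref{gram}, this remains true if we omit some labels from the large terms. We put two kinds of contributions into $\xi^3_{x,\alpha}$. In both, the term of $H$ stands to the left of $A_{x,\alpha}$.

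The first kind comes from the translates of $\lambda g(S_k+S_k^*)$, where $k$ belongs to our own layout. There are at most $2L^dM_0$ such labels, and at most $(2L)^d$ relevant translates. By \eqref{gram}, their total norm is at most $CM_0^{-1/2}=CT^{-4d-2}$.

The second kind comes from long small terms $\Psi^{\rm s}_{\ell'}$ whose cube contains a block of $\Lambda_B+x$. Since $\ell'\le T^2$, such a term has rank at most $\exp(C\log^2L)$. By Lemma \ref{fresh}(ii), these contributions are negligible.

Using $\|\cdot\|_-\le T^{1/2}\|\cdot\|$ and $n\le T^{4d}$, we get
\begin{equation}\label{xi3}
\Big\|\sum_x\xi^3_{x,\alpha}\Big\|_-\le\|\psi\|/T .
\end{equation}

Let $\xi^2_{x,\alpha}$ be everything else, including $A_{x,\alpha}\psi'$. We claim that it lies in $\Ran\one(\sP_x\ge1)$. This is clear for the contributions in which $A_{x,\alpha}$ acts last. An operator $S_k$ or $S_k^*$ of another layout misses a block of $\Lambda_B+x$, by Lemma \ref{layout}(ii).

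It remains to consider a long small term whose cube contains no block of $\Lambda_B+x$. Such a cube misses one of the blocks of the first cell. Indeed, an arc of $\Z/N\Z$ that meets three disjoint intervals contains one of them. So a cube that meets all blocks of a cell contains one of these blocks.

The claim and Lemma \ref{fresh}(iii) give
\begin{equation}\label{xi2}
\Big\|\sum_x\xi^2_{x,\alpha}\Big\|_-\le C\sqrt n\,\big(\|\psi\|/L+\|\psi'\|\big).
\end{equation}

\subsubsection{Proof of Proposition \ref{lower}}

We apply Lemma \ref{avg} to each pair $\chi_\alpha,\chi'_\alpha$ and sum over $\alpha$. By \eqref{overlap}, the first terms on the right add up to at most
\[
C\ell_1\sqrt{mn}\,\|\psi\|\Big(\sum_c\fq_c\Big)^{1/2}\le\frac n\ell\|\psi\|^2+L^{d+1}\sum_c\fq_c .
\]
Recall that $m\ge\kappa|\Lambda|/(2\ell^d)$. By \eqref{minus} and \eqref{xi1}, the contribution of $\xi^1$ is at most
\[
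\frac{C\sqrt{\ell_1}\,\sigma}{\nu_*m}\,n\|\psi\|^2\le C\ell_1^{-1/2}\ell^{2d+p+2}\,n\|\psi\|^2=\frac{Cn}{\ell}\|\psi\|^2 .
\]
By \eqref{minus}, \eqref{xi3} and \eqref{xi2}, the contributions of $\xi^2$, $\xi^3$ and $\varepsilon\|\chi'_\alpha\|_-$ are at most
\[
\frac{C\ell_1}{\nu_*\sqrt m}\,n\big(\|\psi\|^2+\|\psi'\|^2\big),
\]
and $\ell_1/(\nu_*\sqrt m)=L^{-d/2+o(1)}$. Comparison with the first identity in \eqref{overlap} proves the proposition. \qed

\subsection{Choice of the phases}

Apply Proposition \ref{lower} to $\psi=\psi_E(z)$. Average over the $M_0$ layouts of our design, and integrate over $E$ and over the good values of $z$. The other values of $z$ contribute at most $\ee^{2\theta-\sqrt D}=o(1)$ to the left side of \eqref{goal}. By \eqref{planch} and Proposition \ref{upper},
\[
\int h(t)^2\ip{\Omega(t)}{\overline O\,\Omega(t)}\,dt\le o(1)+C\varepsilon L^{4d+2p+4}=o(1).
\]
This proves \eqref{goal}.

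The left side of \eqref{goal} is the derivative of $\log Z$ with respect to $\theta$. The function $\log Z$ is convex in $\theta$ and vanishes at $\theta=0$. Hence $\log Z\le\theta\varepsilon'_\ell$, where $\varepsilon'_\ell\to0$. Let $\sX_{\max}$ be the largest eigenvalue of $\sX$. Since $\E\,\ee^{\theta\sX_{\max}}\le q^nZ$, Markov's inequality gives
\[
\mathbb P\big(\sX_{\max}>\varepsilon'_\ell+L^{-1/2}\big)\le q^n\ee^{-n\sqrt L}\le\ee^{-L}.
\]
This bound is uniform in $N$, in $(\Phi,\lambda)$, and in the good phases of the other scales, subject to $\|\Theta'-\Phi_0\|_0\le\delta$.

The set $\mathcal K_r$ has finite dimension, so it has a $T^{-4d-2}$-net whose size is polynomial in $L$. We take the union bound over this net and over $N\le T^4$, and apply the Borel--Cantelli lemma. Thus, for almost every choice of phases that is good on all scales, and for all large $\ell$, we have $\sX\le\varepsilon'_\ell+L^{-1/2}$ for all these $N$ and all net points with $\|\Theta'-\Phi_0\|_0\le\delta$.

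Finally, let $(\Phi,\lambda)\in\mathcal K_r$ satisfy $\|\Theta-\Phi_0\|_0\le\delta/2$. For large $\ell$, the nearest net point satisfies $\|\Theta'-\Phi_0\|_0\le\delta$. Passing to this point changes $\ee^{itH}$ by $O(nT\cdot T^{-4d-2})=o(1)$ for $|t|\le T$. Replacing $O_\ell(\Theta)$ by the observable $O_\ell(\Theta')$ of the net point causes a further error $o(1)$. This proves \eqref{mainest}. There are only countably many designs and values of $r$, so Theorem \ref{main} follows. \qed

\begin{thebibliography}{BWGE}
\small
\bibitem[AF]{AF} W.~K. Abou Salem, J. Fr\"ohlich: Adiabatic theorems and reversible isothermal processes. Lett. Math. Phys. 72 (2005).
\bibitem[AGS]{AGS} L. Ambrosio, N. Gigli, G. Savar\'e: {\it Gradient Flows in Metric Spaces and in the Space of Probability Measures.} Birkh\"auser, 2005.
\bibitem[BDF]{BDF} S. Bachmann, W. De Roeck, M. Fraas: The adiabatic theorem and linear response theory for extended quantum systems. Commun. Math. Phys. 361 (2018).
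\bibitem[BFS]{BFS} V. Bach, J. Fr\"ohlich, I.~M. Sigal: Return to equilibrium. J. Math. Phys. 41 (2000).
\bibitem[BKL]{BKL} G. Biroli, C. Kollath, A. L\"auchli: Effect of rare fluctuations on the thermalization of isolated quantum systems. Phys. Rev. Lett. 105 (2010).
\bibitem[BR]{BR} O. Bratteli, D.~W. Robinson: {\it Operator Algebras and Quantum Statistical Mechanics 2.} Springer, 1997.
\bibitem[BWGE]{BWGE} C. Bertoni, C. Wassner, G. Guarnieri, J. Eisert: Typical thermalization of low-entanglement states. arXiv:2403.18007.
\bibitem[CES]{CES} G. Cipolloni, L. Erd\H os, D. Schr\"oder: Eigenstate thermalization hypothesis for Wigner matrices. Commun. Math. Phys. 388 (2021).
\bibitem[De]{De} J.~M. Deutsch: Quantum statistical mechanics in a closed system. Phys. Rev. A 43 (1991).
\bibitem[DJ]{DJ} J. Derezi\'nski, V. Jak\v si\'c: Return to equilibrium for Pauli--Fierz systems. Ann. Henri Poincar\'e 4 (2003).
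\bibitem[ES]{ES} B. Efron, C. Stein: The jackknife estimate of variance. Ann. Statist. 9 (1981).
\bibitem[FM]{FM} J. Fr\"ohlich, M. Merkli: Another return of ``Return to Equilibrium''. Commun. Math. Phys. 251 (2004); arXiv:math-ph/0410011.
\bibitem[JP]{JP} V. Jak\v si\'c, C.-A. Pillet: On a model for quantum friction III. Ergodic properties of the spin-boson system. Commun. Math. Phys. 178 (1996).
\bibitem[JPS]{JPS} V. Jak\v si\'c, C.-A. Pillet, A. Szczepanek: Approach to equilibrium in translation-invariant quantum systems: structural results II. arXiv:2610.21475.
\bibitem[JPT1]{JPT1} V. Jak\v si\'c, C.-A. Pillet, C. Tauber: Approach to equilibrium in translation-invariant quantum systems: some structural results. arXiv:2204.00440.
\bibitem[JPT2]{JPT2} V. Jak\v si\'c, C.-A. Pillet, C. Tauber: A note on adiabatic time evolution and quasi-static processes in translation-invariant quantum systems. Ann. Henri Poincar\'e 25 (2024).
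\bibitem[LR]{LR} E.~H. Lieb, D.~W. Robinson: The finite group velocity of quantum spin systems. Commun. Math. Phys. 28 (1972).
\bibitem[Mo]{Mo} T. Mori: Weak eigenstate thermalization with large deviation bound. arXiv:1609.09776.
\bibitem[NOS]{NOS} B. Nachtergaele, Y. Ogata, R. Sims: Propagation of correlations in quantum lattice systems. J. Stat. Phys. 124 (2006).
\bibitem[NY]{NY} B. Nachtergaele, H.-T. Yau: Derivation of the Euler equations from quantum dynamics. Commun. Math. Phys. 243 (2003); arXiv:math-ph/0209027.
\bibitem[RW]{RW} G.~A. Raggio, R.~F. Werner: Quantum statistical mechanics of general mean field systems. Helv. Phys. Acta 62 (1989).
\bibitem[SM]{SM} N. Shiraishi, T. Mori: Systematic construction of counterexamples to the eigenstate thermalization hypothesis. Phys. Rev. Lett. 119 (2017).
\bibitem[Sr]{Sr} M. Srednicki: Chaos and quantum thermalization. Phys. Rev. E 50 (1994).
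\bibitem[SW]{SW} B. Simon, T. Wolff: Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. Comm. Pure Appl. Math. 39 (1986).
\bibitem[Zh]{Zh} M. Zhandry: How to record quantum queries, and applications to quantum indifferentiability. CRYPTO 2019.
\end{thebibliography}

\end{document}
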